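\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mt}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\Dm}{\mathcal{D}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\Bm}{\mathcal{B}}
\newcommand{\Ym}{\mathcal{Y}}
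\newcommand{\Sf}{\mathfrak{S}}

\begin{document}

\title{Linnik's problem for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The invariant Cox coordinates of a spherical variety define a family of
homogeneous spaces. For split spherical varieties over $\Q$ without simple
roots of type $N$, we show that the integral points on the members of this
family are equidistributed with the Hardy--Littlewood density, uniformly
in the member. The stabilizers need not be reductive or maximal, and the
prescribed values of the coordinates are arbitrary nonzero integers.
We deduce an integral local-global principle and an asymptotic formula for
simultaneous prime values of the invariant coordinates.
\end{abstract}

\maketitle

\section*{Introduction}

Unless stated otherwise, varieties and algebraic groups are defined over
$\Q$. We write $\Ad$ for the ring of adeles.

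Let $G$ be a split simply connected semisimple group with Borel subgroup
$B=TU$, and let $C$ be a split torus. A normal geometrically integral
$G\times C$-variety $Y$ is \emph{spherical} if $B\times C$ has a dense orbit.
We call it \emph{split} if all $B\times C$-invariant prime divisors in
$Y_{\overline\Q}$ are defined over $\Q$. We fix a split spherical variety
$Y$ with only constant units and with free class group $\Cl(Y)$. Both
conditions hold if $Y$ is smooth and complete.

Let $\Rm$ be the Cox ring of $Y$ and $Z\coloneqq\Spec\Rm$. The group
$\widetilde G\coloneqq G\times S$ acts on $Z$, where $S$ is the product of
$C$ and the torus with character lattice $\Cl(Y)$. We denote by
$W_1,\ldots,W_n\in\Rm$ the canonical sections of the $G\times C$-invariant
prime divisors. The other $B\times C$-invariant prime divisors are called
\emph{colors}. They form a set $\Dm$ with $r$ elements and have canonical
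sections $z_D$. We leave aside the toric case $r=0$.

By the work of Brion \cite{Br} and Gagliardi \cite{Ga}, the relations of
$\Rm$ arise from the equations of a homogeneous space by inserting monomials
in the $W_i$. Geometrically,
\[
\pi\coloneqq(W_1,\ldots,W_n)\colon Z\to\A^n
\]
is a family of degenerations of that space. It is smooth on the open set
\[
V\coloneqq G\cdot Z^\circ,\qquad\text{where }
Z^\circ\coloneqq\{z_D\ne0\text{ for all }D\in\Dm\}.
\]
The complement of $V$ has codimension at least two, and $V$ contains the
universal torsor if $Y$ is smooth and toroidal. If no coordinate of $w$
vanishes, the fibre $V_w\coloneqq V\cap\pi^{-1}(w)$ is homogeneous under $G$.

In arithmetic, Cox rings are used to turn rational points into integral
solutions of equations. For spherical varieties this has been carried out in
semisimple rank one (cf.~\cite{BBDG}). We consider a finer question in
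arbitrary rank: how are the integral solutions distributed when the values
of all the $W_i$ are prescribed? This is an instance of \emph{Linnik's
problem} on level sets of invariant polynomials (cf.~\cite{Sa}). Its
difficulty is that the level may grow together with the solutions, so that
one has to deal with a growing number of arithmetic orbits. These might
concentrate along intermediate subgroups or escape to infinity.

We need some more notation. Let $\omega_D$ be the highest weight of the
simple $G$-module generated by $z_D$. A simple root $\alpha$ is
\emph{of type $N$} if $\langle\omega_D,\alpha^\vee\rangle=2$ for some $D$.
Equivalently, $2\alpha$ is a spherical root (cf.~\cite{Lu}).

There is a nowhere vanishing relative volume form $\omega$ for $V\to\A^n$,
unique up to a constant. The torus $S$ acts on it by a character $J$.
For a place $v$ and $w\in\Q_v^n$, let $\tau_{v,w}$ be the measure
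$|\omega|_v$ on $V_w(\Q_v)$. We fix a model of $V$ away from a sufficiently
large finite set of primes $\Pm_0$. For $w\in(\Z\setminus0)^n$ the product
\[
\Sf(w)\coloneqq\prod_{p\notin\Pm_0}\sigma_p(w),\qquad
\sigma_p(w)\coloneqq\tau_{p,w}(V(\Z_p)),
\]
converges absolutely, so $\tau_w\coloneqq\prod_v\tau_{v,w}$ is a measure on
$V_w(\Ad)$.

An element $t$ of the identity component of $S(\R)$ multiplies $z_D$ and
$W_i$ by positive numbers $t_D$ and $t_i$. We let $t$ act on $V(\Ad)$ through
the real place and set $H(t)\coloneqq\min_D t_D$. We fix an arbitrary
constant $A\ge1$ and call $t$ \emph{admissible} if all $t_D$ and $t_i$ are at
most $H(t)^A$.

\begin{mt}
Assume that no simple root is of type $N$, and let $f\in C_c(V(\Ad))$.
For admissible $t$ with $H(t)\to\infty$, we have
\[
\sum_{y\in V_w(\Q)}f(t^{-1}y)
=\int_{V_w(\Ad)}f(t^{-1}y)\,d\tau_w(y)+o\bigl(\Sf(w)J(t)\bigr)
\]
uniformly in $w\in(\Z\setminus0)^n$.
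\end{mt}

The sum counts integral points of $V_w$ which satisfy congruence conditions
and lie in a real region dilated by $t$. The integral is the product of the
singular integral and the singular series, and $\Sf(w)J(t)$ is its natural
order of magnitude. The theorem covers the case of fixed $w$, the Linnik
range $w_i\asymp t_i$, and everything in between. Since it holds for each
$w$, it can be summed over sparse sets such as the primes.

The assumption on type $N$ cannot simply be omitted. For $\SL_2$ acting on
$\Pb^2$, the map $\pi$ is the discriminant of a binary quadratic form, and
the singular series diverges if $w$ is a square. Equidistribution in that
case is the subject of Duke's theorem \cite{Du}. We also note that our proof
gives no rate of convergence.

There are seven sections. Sections~\ref{geo} and~\ref{loc} contain the
geometric and the local preparations. In Section~\ref{ave} we compute the
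average of the counting function over $U$ and some of its Fourier
coefficients. This is possible because $\Rm^U$ is a polynomial ring.
In Section~\ref{lim} we deduce that limits of the counting measures cannot
concentrate along intermediate subgroups. Measure rigidity then yields the
Main Theorem in Section~\ref{pro}. Applications and examples are given in
Section~\ref{exa}, and earlier work is discussed in Section~\ref{com}.

\section{The invariant map $\pi$}
\label{geo}

From now on, no simple root is of type $N$. Over $\Q$ and over
$\overline\Q$, the ring $\Rm$ is finitely generated and factorial, its units
are constant, and the $z_D$ and $W_i$ are pairwise nonassociated primes
(cf.~\cite[Section~4]{Br} and \cite[Section~1.5]{ADHL}). We set
$\widetilde T\coloneqq T\times S$ and $z\coloneqq(z_D)_{D\in\Dm}$. A bar
over a tuple denotes the product of its entries, so
$\bar z=\prod_D z_D$. Let $P_u\subseteq U$ be the unipotent radical of the
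stabilizer $P$ of the line $\Q\bar z$.

\begin{lemma}
\label{le:str}
\leavevmode
\begin{enumerate}
\item We have $\Rm^U=\Q[z,W]$ and $\Rm^G=\Q[W]$. The $\widetilde T$-weights
of the $z_D$ and $W_i$ are linearly independent.
\item The map $(z,W)\colon Z^\circ\to\Gm^r\times\A^n$ is a $P_u$-torsor
with a $\widetilde T$-equivariant section $y(z,w)$.
\item The form $\omega$ exists and is $G$-invariant. On $Z^\circ$ it equals
$\kappa(z)\,du\,dz$, where $\kappa$ is a constant times a Laurent monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\widetilde T$-eigenvector in $\Rm^U$ is a section with
$B\times C$-invariant divisor, hence a multiple of a monomial. The quotient
of two monomials of equal weight is a $B\times C$-invariant rational function
on $Y$, hence constant. Since $\omega_D\ne0$ for all $D$, we obtain (1).

The local structure theorem (cf.~\cite[Section~4.2]{Ti}) gives
$Z^\circ\cong P_u\times\Sigma$, where $\Sigma$ is stable under $S$ and the
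standard Levi subgroup of $P$. The highest weight vectors in
$\Q[\Sigma]=\Q[Z^\circ]^{P_u}$ lie in $\Q[z^{\pm1},W]$, which is spanned by
$P$-eigenvectors. Thus $\Q[\Sigma]=\Q[z^{\pm1},W]$, which is (2).

In particular, $\pi$ is smooth on $V$. No divisor $\{z_D=0\}$ is
$G$-invariant, so $Z\setminus V$ has codimension at least two. Therefore $V$
has trivial Picard group and constant units, and (3) follows.
\end{proof}

By (1), there are an integer $\ell\ge1$ and a homomorphism
$\iota\colon\Gm^r\to\widetilde T$ such that $\iota(x)$ multiplies each $z_D$
by $x_D^\ell$ and fixes each $W_i$.

For $I\subseteq\{1,\ldots,n\}$, let $V_I\subseteq V$ be the set where exactly
the $W_i$ with $i\in I$ vanish. By (2), $V_I\cap Z^\circ$ is a
$B\times S$-orbit, so $V_I$ is a $\widetilde G$-orbit. The $G$-orbits in
$V_\emptyset$ therefore have equal dimension. As $\Q(Z)^G=\Q(W)$, they are
the fibres of $\pi$.

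For a simple root $\alpha$, let $G_\alpha\cong\SL_2$ be the corresponding
subgroup of $G$. Let $U^\alpha$ be the kernel of the root coordinate
$U\to\mathbb G_a$, $u\mapsto u_\alpha$. It is normalized by $G_\alpha$.
We set
$\Dm(\alpha)\coloneqq\{D:\langle\omega_D,\alpha^\vee\rangle\ne0\}$.
One always has $\sum_D\langle\omega_D,\alpha^\vee\rangle\le2$
(cf.~\cite{Lu} and \cite[Section~30]{Ti}). Hence
$\langle\omega_D,\alpha^\vee\rangle=1$ for $D\in\Dm(\alpha)$, and
$\Dm(\alpha)$ has zero, one, or two elements. We say that $\alpha$ is
\emph{of type $P$, $U$, or $T$} respectively.

For $D\in\Dm(\alpha)$ there is $a_D\in\Rm$, depending on $\alpha$, such that
$G_\alpha$ acts on the column $(a_D,z_D)^t$ by matrix multiplication. Let
$M_\alpha$ be the matrix formed by these columns. We write
\[
M_\alpha=\begin{pmatrix}a\\c\end{pmatrix}\ \text{in type $U$},\qquad
M_\alpha=\begin{pmatrix}a&b\\c&d\end{pmatrix}\ \text{in type $T$},
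\]
with an index $\alpha$ on the entries if necessary. The function
$\theta_\alpha\coloneqq a/c$ is $S$-invariant and satisfies
$\theta_\alpha(uy)=\theta_\alpha(y)+u_\alpha$ for $u\in U$. We also set
$z^\alpha\coloneqq(z_D)_{D\notin\Dm(\alpha)}$ and
$Z^\alpha\coloneqq G_\alpha Z^\circ$. This is the open set where no entry of
$z^\alpha$ and no column of $M_\alpha$ vanishes.

\begin{lemma}
\label{le:fib}
For every field $F\supseteq\Q$, the fibres of the $G_\alpha$-equivariant map
$(M_\alpha,z^\alpha,W)$ on $Z^\alpha(F)$ are the $U^\alpha(F)$-orbits.
\end{lemma}

\begin{proof}
The map is $U^\alpha$-invariant. Two points of a fibre can be moved into
$Z^\circ$ by the same element of $G_\alpha(F)$. Then they differ by some
$u\in P_u(F)$. In type $P$ we have $P_u\subseteq U^\alpha$. In the other
types, $\theta_\alpha$ shows that $u_\alpha=0$.
\end{proof}

Let $\alpha$ be of type $T$ and $m_\alpha\coloneqq\det M_\alpha$. If
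$m_\alpha$ were zero, the prime $c$ would divide $a$, and the divisor
$\{c=0\}$ would be $G_\alpha$-invariant, which is false. By
Lemma~\ref{le:str}, $m_\alpha$ is therefore a nonzero constant times a
monomial in $z^\alpha$ and $W$. The function
\[
h_\alpha\coloneqq cd/m_\alpha=(a/c-b/d)^{-1}
\]
is $S$-invariant and has $B$-weight $\alpha$. The exponent $n_{D,\alpha}$
of $z_D$ in $h_\alpha$ is $1$ for $D\in\Dm(\alpha)$ and nonpositive
otherwise. Comparing weights, we obtain
\begin{equation}
\label{eq:car}
\sum_{D\in\Dm(\beta)}n_{D,\alpha}=\langle\alpha,\beta^\vee\rangle
\end{equation}
for every simple root $\beta$. This has the following consequence.

\begin{lemma}
\label{le:ort}
Let $\alpha$ and $\beta$ be orthogonal simple roots of type $T$. If they have
no color in common, then $n_{D,\alpha}=0$ for $D\in\Dm(\beta)$. Otherwise,
$n_{D,\alpha}=-1$ for one $D\in\Dm(\beta)$. \qed
\end{lemma}

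We call a set of simple roots \emph{separated} if its elements are of type
$T$, are pairwise orthogonal, and pairwise have no color in common.

\section{Local densities}
\label{loc}

We take $\Pm_0$ so large that it contains the prime factors of $6\ell$ and
that the constructions of Section~\ref{geo} extend over $\Z[1/\Pm_0]$. In
this section, $p$ denotes a prime outside $\Pm_0$. Since $\pi$ is smooth on
$V$, the measures $\tau_{v,w}$ depend weakly continuously on $w\in\Q_v^n$.
Vanishing coordinates are allowed here.

\begin{lemma}
\label{le:int}
There is $0<\delta<1/4$ such that, for every compact
$\Omega\subseteq V(\Q_v)$,
\[
\int_\Omega|\bar z|_v^{-4\delta}\,d\tau_{v,w}\ll_\Omega1
\]
uniformly in $w$. For $\Omega=V(\Z_p)$ the bound is also uniform in $p$.
Moreover, $(1-1/p)^r\le\sigma_p(w)\le1+O(1/p)$ for $w\in\Z_p^n$.
\end{lemma}

\begin{proof}
Let $U^-$ be the unipotent subgroup opposite to $U$. For $y\in V$, the
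function $u\mapsto\bar z(uy)$ on $U^-$ is a polynomial of bounded degree.
It is nonzero because $BU^-$ is dense in $G$. Its largest coefficient is
bounded below for $y\in\Omega$, and it is nonzero modulo $p$ for
$y\in V(\Z_p)$.

Such a polynomial has absolute value at most $\eta$ on a subset of the unit
ball of measure $O(\eta^{\delta'})$, where $\delta'>0$ and the implied
constant do not depend on $p$ (cf.~\cite{KT}). The masses
$\tau_{v,w}(\Omega)$ are bounded, and so are
$\sigma_p(w)=p^{-\dim V_w}\#V_w(\F_p)$. Since $\tau_{v,w}$ is $G$-invariant,
averaging over the unit ball of $U^-$ proves the first claim. It also gives
$\tau_{p,w}(V(\Z_p)\setminus Z^\circ(\Z_p))\ll1/p$. Finally,
$Z^\circ(\Z_p)$ has measure $(1-1/p)^r$.
\end{proof}

\begin{lemma}
\label{le:eve}
Let $w\in\Z_p^n$, let $\beta$ be a simple root, and restrict $\tau_{p,w}$ to
$Z^\beta(\Z_p)$.
\begin{enumerate}
\item In type $U$, its image under $(a,c,z^\beta)$ is the additive Haar
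measure on the set where $(a,c)$ is primitive and $z^\beta$ consists of
units.
\item In type $T$, if $m_\beta$ is a unit on $V_w\cap Z^\beta(\Z_p)$, the
same holds for $(c,d,z^\beta)$.
\item In type $T$, if $m_\beta$ is not a unit there, the set where
$v_p(c)=v_p(d)=1$ has measure $\gg1/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\SL_2(\Z_p)$ is transitive on primitive columns and on matrices
with a given unit determinant. In (1) and (2), the image is therefore uniform
in the first two variables, and Lemma~\ref{le:str} determines it on
$Z^\circ(\Z_p)$.

In (3), the two columns are primitive and proportional modulo $p$. After
multiplication by a random element of $\SL_2(\Z_p)$, both $c$ and $d$ are
divisible by $p$ with probability $1/(p+1)$. Each is divisible by $p^2$
with probability $1/(p^2+p)$.
\end{proof}

\begin{lemma}
\label{le:den}
Let $w\in(\Z_p^*)^n$, and let $\rho_p^0$ be the density of the image of
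$\tau_{p,w}|_{V(\Z_p)}$ under $z$. Then
$\int_{\Z_p^r}|\rho_p^0-1|\,dz\ll p^{-2}$. In particular,
$\sigma_p(w)=1+O(p^{-2})$.
\end{lemma}

\begin{proof}
For each $D$ choose $\beta$ with $D\in\Dm(\beta)$. Let $Z'$ be the union of
$Z^\circ$ and the sets $\{a_D\prod_{D'\ne D}z_{D'}\ne0\}$. Its complement is
$\widetilde T$-invariant and has codimension at least two in $Z$. It
therefore has codimension at least two in every fibre over $\Gm^n$, also
modulo $p$ after enlarging $\Pm_0$. Thus $V(\Z_p)\setminus Z'(\Z_p)$ has
measure $O(p^{-2})$.

By Lemma~\ref{le:eve}, the density coming from $Z'(\Z_p)$ is $1$ where all
$z_D$ are units, is $1+O(1/p)$ where exactly one is not, and vanishes on the
remaining set, which has measure $O(p^{-2})$.
\end{proof}

It follows that $\Sf(w)$ converges absolutely and that
$|\bar w|^{-\varepsilon}\ll_\varepsilon\Sf(w)\ll_\varepsilon
|\bar w|^\varepsilon$.

\section{Averages over the unipotent subgroup}
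\label{ave}

We call $f=\prod_vf_v\in C_c(V(\Ad))$ \emph{factorizable} if the $f_p$ are
locally constant and almost all of them are the characteristic functions of
the sets $V(\Z_p)$. Such functions span a dense subspace. For a unipotent
group $U'$ we give $[U']\coloneqq U'(\Ad)/U'(\Q)$ its invariant probability
measure. Let $\psi$ be the standard character of $\Ad/\Q$. For a set $\Theta$
of simple roots and $\xi\in(\Q^*)^\Theta$ we define
\[
I(f,\xi)\coloneqq\int_{[U]}\ \sum_{y\in(V_w\cap Z^\circ)(\Q)}
f(t^{-1}uy)\,\psi\Bigl(\sum_{\alpha\in\Theta}\xi_\alpha u_\alpha\Bigr)\,du,
\]
and we write $I(f)$ if $\Theta$ is empty. Limits are taken as in the Main
Theorem, and we abbreviate $H\coloneqq H(t)$. We may assume $w_i\ll t_i$, as
otherwise all sums and integrals vanish. Hence
$\Sf(w)\gg_\varepsilon H^{-\varepsilon}$.

\begin{prop}
\label{pr:ave}
For factorizable $f$ we have
\[
I(f)=\int f(t^{-1}y)\,d\tau_w(y)+o(\Sf(w)J(t)).
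\]
If $\Theta$ is nonempty and separated, then $I(f,\xi)=o(\Sf(w)J(t))$.
\end{prop}

\begin{proof}
We treat both claims together. For $\alpha\in\Theta$ we order the two colors
so that $t_{c_\alpha}\le t_{d_\alpha}$.

\emph{Step 1: unfolding.} Let
$F(y)\coloneqq f(t^{-1}y)\psi(\sum\xi_\alpha\theta_\alpha(y))=\prod_vF_v(y_v)$.
The fibres of $z$ on $V_w\cap Z^\circ$ are $P_u$-torsors, and $U$ preserves
each of them together with its invariant measure. Lemma~\ref{le:str} and the
product formula give
\begin{equation}
\label{eq:unf}
I(f,\xi)=\sum_{z\in(\Q^*)^r}\prod_v\rho_v(z),\qquad
\rho_v(z)\coloneqq|\kappa(z)|_v\int_{P_u(\Q_v)}F_v(uy(z,w))\,du.
\end{equation}
Here $\rho_v$ is the density of the image of $F_v\tau_{v,w}$ under $z$. Let
$\rho_v^0$ be the same density for $|f|$ and $\Theta=\emptyset$, so that
$|\rho_v|\le\rho_v^0$.

Choose a finite set $\Pm\supseteq\Pm_0$ outside which $f_p$ is the
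characteristic function of $V(\Z_p)$ and the $\xi_\alpha$ are units. After
rescaling the $z_D$ by products of primes in $\Pm$, only integral $z$
contribute.

\emph{Step 2: the finite places.} We set $e_p\coloneqq0$ for $p\in\Pm$. For
$p\notin\Pm$ we set $e_p\coloneqq\prod_{\alpha\in\Theta}e_{p,\alpha}$, where
\[
e_{p,\alpha}(z)\coloneqq
\begin{cases}
1&\text{if }p\nmid c_\alpha,\\
\psi_p\bigl(\xi_\alpha m_\alpha/(c_\alpha d_\alpha)\bigr)
&\text{if }p\mid c_\alpha\text{ and }p\nmid d_\alpha,\\
0&\text{otherwise.}
\end{cases}
\]
Let $r_p\coloneqq\rho_p-e_p$. Since $a/c=b/d+m_\alpha/(cd)$, we have
$\rho_p=e_p\rho_p^0$ if $p\notin\Pm$ and $p^2\nmid\bar z$. Therefore
$|r_p|\le g_p$, where
\[
g_p\coloneqq|\rho_p^0-1|+2\cdot\mathbf1_{p^2\mid\bar z}\quad(p\notin\Pm),
\qquad g_p\coloneqq\rho_p^0\quad(p\in\Pm).
\]
The action of $\iota$ shows that $g_p$ is invariant under a subgroup of
$(\Z_p^*)^r$ of bounded index. On each set where the vector $v_p(z)$ is
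constant, its supremum is thus bounded by a constant times its mean. By
H\"older's inequality,
\[
\sum_{j\in\Z_{\ge0}^r}p^{-(1-\delta)\sum_Dj_D}\sup_{v_p(z)=j}|r_p|
\ll\int g_p|\bar z|_p^{-\delta}
\le\Bigl(\int g_p\Bigr)^{3/4}\Bigl(\int g_p|\bar z|_p^{-4\delta}\Bigr)^{1/4}.
\]
By Lemmas~\ref{le:int} and~\ref{le:den}, this is $O(1)$ for all $p$, and it
is $O(p^{-3/2})$ if $p\notin\Pm$ and $p\nmid\bar w$.

For $p\notin\Pm$ the function $r_p$ vanishes on $(\Z_p^*)^r$. Expanding the
product, we obtain
\begin{equation}
\label{eq:exp}
\rho(z)\coloneqq\prod_p\rho_p(z)
=\sum_{k\in\Z_{>0}^r}R_k(z)\prod_{p\notin\Pm,\ p\nmid\bar k}e_p(z),
\end{equation}
where $R_k$ is the product of $r_p\cdot\mathbf1_{v_p(z)=v_p(k)}$ over the
primes which lie in $\Pm$ or divide $\bar k$. On the support of $R_k$ we have
$k_D\mid z_D$ for all $D$, and the estimate above gives
\begin{equation}
\label{eq:sum}
\sum_k\|R_k\|_\infty\,\bar k^{-1+\delta}\ll_\varepsilon H^\varepsilon.
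\end{equation}

Furthermore, $R_k$ is periodic modulo $q_k\coloneqq q_0\bar k^3$, where $q_0$
is a fixed integer whose set of prime factors is $\Pm$. Indeed, let
$p\notin\Pm$ and $j\coloneqq v_p(\bar k)\ge1$. If $v_p(z)=v_p(k)$, any change
of $z$ by a multiple of $p^{3j}$ is effected by some $\iota(x)$ with
$x\equiv1\bmod p^{2j}$. This element preserves $f_p\tau_{p,w}$. It changes
$\theta_\alpha$ and $m_\alpha/(c_\alpha d_\alpha)$ by elements of $\Z_p$,
because both lie in $p^{-j}\Z_p$. For $p\in\Pm$ the same argument applies
with an additional fixed power of $p$.

\emph{Step 3: sums over boxes.} Let $\Bm\subseteq(\R^*)^r$ be a product of
intervals on which $|z_D|\le L_D$, where $L_D\ll t_D$. It contains
$O(\bar L/\bar k)$ points in the support of $R_k$. Hence
\begin{equation}
\label{eq:cru}
\sum_{z\in\Bm\cap\Z^r}|\rho(z)|\ll_\varepsilon H^\varepsilon\bar L.
\end{equation}
Assume that all $L_D\ge H^{1/2}$, and that all $L_D\asymp t_D$ if
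$\Theta\ne\emptyset$. We claim that
\begin{equation}
\label{eq:box}
\sum_{z\in\Bm\cap\Z^r}\rho(z)
=\mathbf1_{\Theta=\emptyset}\vol(\Bm)\prod_p\int f_p\,d\tau_{p,w}
+O(H^{-\delta/40}\bar L).
\end{equation}
By \eqref{eq:sum}, the terms of \eqref{eq:exp} with $\bar k>H^{1/20}$ can be
neglected. The other terms satisfy
$\sum\|R_k\|_\infty q_k\ll H^{1/5+\varepsilon}$. It therefore suffices to
evaluate each of them with an error
$O(\|R_k\|_\infty q_kH^{-1/2+\varepsilon}\bar L)$.

If $\Theta=\emptyset$, this follows from periodicity. The mean values of the
$R_k$ add up to the product in \eqref{eq:box}, and \eqref{eq:sum} bounds the
tail of that series as well.

Otherwise, choose $\alpha\in\Theta$ and fix all variables except
$d=d_\alpha$. By Lemma~\ref{le:ort}, the factors $e_{p,\beta}$ with
$\beta\ne\alpha$ do not depend on $d$. On the support of $R_k$ we have
$c=\pm k_cc_1$ with $c_1>0$ prime to $q_k$, and
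\[
\prod_{p\nmid q_k}e_{p,\alpha}
=\mathbf1_{(d,c_1)=1}\exp\bigl(2\pi\sqrt{-1}\,b_1d^{-1}/c_1\bigr).
\]
Here $d^{-1}$ is the inverse modulo $c_1$, the integer $b_1$ does not depend
on $d$, and $(b_1,c_1)=(m_\alpha,c_1)$. We split the sum over $d$ into
residue classes modulo $q_k$ and complete each part. Weil's bound for
Kloosterman sums and the bound $(b_1,c_1)$ for the Ramanujan sum show that
the sum over $d$ is
\[
\ll\|R_k\|_\infty\,q_k\,(m_\alpha,c_1)
\bigl(L_d/c_1+c_1^{1/2+\varepsilon}\bigr).
\]
The number $m_\alpha\ne0$ does not depend on $c$ and has height $H^{O(1)}$.
Summing over $c_1\le L_c$ gives
$O(\|R_k\|_\infty q_kH^\varepsilon(L_d+L_c^{3/2}))$. As
$H\ll L_c\ll L_d$, we have $L_d+L_c^{3/2}\ll H^{-1/2}L_cL_d$. This proves
\eqref{eq:box}.

\emph{Step 4: the real place.} We have
\[
\rho_\infty(z)=J(t)\Bigl(\prod_Dt_D^{-1}\Bigr)\varrho(z/t,w/t),
\]
where the quotients are taken coordinatewise and $\varrho$ is a fixed
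continuous function on $(\R^*)^r\times\R^n$ with bounded support. Consider a
dyadic box $|x_D|\asymp X_D$ with fixed signs. A fixed compact subset of
$\iota(\R_{>0}^r)$ moves any of its points to any other. Hence the supremum
of $|\varrho|$ on the box is bounded by a constant times the mean of the
density belonging to a larger fixed compact set. Lemma~\ref{le:int} now gives
$\bar X\sup|\varrho|\ll\bar X^\delta$.

Fix $\eta>0$, and cover the region where some $|z_D|<\eta t_D$ by dyadic
boxes. We apply \eqref{eq:box} for $|f|$ and $\Theta=\emptyset$ to the boxes
with all $L_D\ge H^{1/2}$, and \eqref{eq:cru} to the others. The region
contributes
\[
\ll\bigl(\eta^\delta\Sf(w)+H^{-\delta/2+\varepsilon}\bigr)J(t)
\]
to \eqref{eq:unf}. It contributes $O(\eta^\delta\Sf(w)J(t))$ to the integral
in the proposition. On the complementary region, $\varrho$ is uniformly
continuous. There we approximate it by step functions and apply
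\eqref{eq:box}. Letting $\eta\to0$ completes the proof.
\end{proof}

For roots of type $U$, the cancellation comes from single primes dividing
the denominator, in the manner of Hooley \cite{Ho}.

\begin{prop}
\label{pr:u}
If $f$ is factorizable and $\Theta=\{\alpha\}$ with $\alpha$ of type $U$,
then $I(f,\xi)=o(\Sf(w)J(t))$.
\end{prop}

\begin{proof}
Let $E_p\subseteq Z^\alpha(\Z_p)$ be the set where $v_p(c)=1$, and take large
integers $p_0<p_1$. We write $f=f'+\sum_{p_0<p\le p_1}f^{(p)}$, where
$f^{(p)}$ is the restriction of $f$ to the points $y$ for which $p$ is the
least prime above $p_0$ with $y_p\in E_p$. All summands are factorizable,
and \eqref{eq:unf} remains valid.

By Lemma~\ref{le:eve}(1), for fixed $z$ the entry $a$ is uniformly
distributed in $\Z_p^*$ on $E_p$. The mean of $\psi_p(\xi_\alpha a/c)$ is
then $-1/(p-1)$. Hence $|I(f^{(p)},\xi)|\le I(|f^{(p)}|)/(p-1)$, and
Proposition~\ref{pr:ave} gives
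\[
\frac{|I(f,\xi)|}{\Sf(w)J(t)}
\ll\frac1{p_0}+\prod_{p_0<p\le p_1}
\Bigl(1-\frac{\tau_{p,w}(E_p)}{\sigma_p(w)}\Bigr)+o(1).
\]
As $\tau_{p,w}(E_p)\gg1/p$, the product tends to zero uniformly in $w$ for
$p_1\to\infty$.
\end{proof}

\section{Limit measures}
\label{lim}

Let $\Ym\coloneqq V(\Ad)$, and consider a sequence $(t_\nu,w_\nu)$ as in the
Main Theorem for which $w_\nu/t_\nu$ is bounded. We take the counting measure
on $V_{w_\nu}(\Q)$, its restriction to $Z^\circ(\Q)$, and $\tau_{w_\nu}$.
We translate these measures by $t_\nu^{-1}$, divide them by
$\Sf(w_\nu)J(t_\nu)$, and call the results $\mu_\nu$, $\mu_\nu^\circ$, and
$\tau_\nu$.

Since $[U]$ is compact, Proposition~\ref{pr:ave} shows that the
$\mu_\nu^\circ$ are bounded on compact sets. So are the $\mu_\nu$, because
finitely many $G(\Q)$-translates of $Z^\circ$ cover $V$. Passing to a
subsequence, we may assume $\mu_\nu\to\mu$, $\mu_\nu^\circ\to\mu^\circ$, and
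\[
(w_\nu/t_\nu,w_\nu)\to w=(w_v)_v\in\R^n\times\widehat\Z^n.
\]
In this section and the next, $w$ denotes this limit, and we write
$\tau_{v,w}$ for $\tau_{v,w_v}$. The $\tau_\nu$ converge to the
$G(\Ad)$-invariant measure
\[
\tau\coloneqq\prod_{v\in\Pm_0\cup\{\infty\}}\tau_{v,w}\times
\prod_{p\notin\Pm_0}\frac{\tau_{p,w}}{\sigma_p(w_p)}.
\]
The measure $\mu$ is $G(\Q)$-invariant and supported on $\pi^{-1}(w)$.
To prove the Main Theorem, it suffices to show that $\mu=\tau$.

Let $\Ym^\circ$ and $\Ym^\alpha$ be the sets of points whose real component
lies in $Z^\circ$ and $Z^\alpha$ respectively. For a $U'(\Q)$-invariant
measure $\lambda$ we set $\Av_{U'}\lambda\coloneqq\int_{[U']}u_*\lambda\,du$.

\begin{lemma}
\label{le:con}
For every simple root $\alpha$ we have
\[
\Av_U\mu^\circ=\Av_{U^\alpha}\mu^\circ=\tau
\qquad\text{and}\qquad
\mu^\circ=\mu|_{\Ym^\circ}=\mu|_{\Ym^\alpha}.
\]
For $\mu$-almost all $y\in\Ym^\alpha$, no column of $M_\alpha(y_\infty)$ lies
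on a rational line.
\end{lemma}

\begin{proof}
Proposition~\ref{pr:ave} gives $\Av_U\mu^\circ=\tau$. In type $P$ we have
$P_u\subseteq U^\alpha$, and $\Av_{P_u}\mu_\nu^\circ$ is already
$U(\Ad)$-invariant. In types $T$ and $U$, the nontrivial Fourier coefficients
of $\Av_{U^\alpha}\mu^\circ$ along $U/U^\alpha$ vanish by
Propositions~\ref{pr:ave} and~\ref{pr:u}. This proves the first formula.

Consequently, every $U^\alpha(\Ad)$-invariant $\tau$-null Borel set is
$\mu^\circ$-null. This applies to $\Ym\setminus\Ym^\circ$. As $\mu$ and
$\mu^\circ$ agree on the open set $\Ym^\circ$, we get
$\mu^\circ=\mu|_{\Ym^\circ}$. It also applies to the set of $y\in\Ym^\circ$
with a column on a rational line. The $G_\alpha(\Q)$-translates of this set
cover the corresponding subset of $\Ym^\alpha$, which contains
$\Ym^\alpha\setminus\Ym^\circ$.
\end{proof}

For $\alpha$ of type $T$, let $F_{p,\alpha}\subseteq V(\Z_p)$ be the set
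where the columns of $M_\alpha$ are nonzero and define points of
$\Pb^1(\Q_p)$ with the same reduction modulo $p$. Let $\Theta_1$ be the set
of roots $\alpha$ of type $T$ with
\[
\sum_{p\notin\Pm_0}\tau_{p,w}(F_{p,\alpha})<\infty.
\]

\begin{lemma}
\label{le:th1}
Every $\alpha\in\Theta_1$ is orthogonal to all other simple roots, and
$m_\alpha$ is a unit on $V_{w_p}\cap Z^\alpha(\Z_p)$ for almost all $p$.
The set $\Theta_1$ is separated.
\end{lemma}

\begin{proof}
If $m_\alpha$ is not a unit there, $F_{p,\alpha}$ contains
$V_{w_p}\cap Z^\circ(\Z_p)$. This can happen only for finitely many $p$.

In general, $F_{p,\alpha}$ contains the points of $V(\Z_p)\cap Z^\circ(\Q_p)$
with $\sum_Dn_{D,\alpha}v_p(z_D)<0$, since $a/c-b/d\in p\Z_p$ at these
points. If $\langle\alpha,\beta^\vee\rangle<0$ for a simple root $\beta$,
they have measure $\gg1/p$ by \eqref{eq:car} and each of the three cases of
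Lemma~\ref{le:eve}. If another root $\beta\in\Theta_1$ shares a color with
$\alpha$, the same holds for almost all $p$ by Lemmas~\ref{le:ort}
and~\ref{le:eve}(2). Both contradict $\alpha\in\Theta_1$.
\end{proof}

The next proposition is the step which rules out concentration along
subgroups.

\begin{prop}
\label{pr:hul}
Let $\alpha\notin\Theta_1$ be a simple root and $E$ a simple $G_\alpha$-module
of dimension at least two. Let $\mathcal A\subseteq\Ym^\alpha$ be a
$G_\alpha(\Q)U^\alpha(\Q)$-invariant Borel set. If there is a Borel map
$\zeta\colon\mathcal A\to\Pb(E)(\Q)$ which is $G_\alpha(\Q)$-equivariant and
$U^\alpha(\Q)$-invariant, then $\mu(\mathcal A)=0$.
\end{prop}

\begin{proof}
Otherwise the restriction $\lambda$ of $\mu$ to some fibre
$\zeta^{-1}(\zeta_0)$ is nonzero. The stabilizer $\Gamma$ of $\zeta_0$ in
$G_\alpha(\Q)$ lies in a proper algebraic subgroup of $\SL_2$, so it is
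virtually solvable. We have
$\sum_{\gamma\in G_\alpha(\Q)/\Gamma}\gamma_*\lambda\le\mu^\circ$, and
$\Av_{U^\alpha}$ commutes with $G_\alpha(\Q)$. By Lemma~\ref{le:con},
\[
\Av_{U^\alpha}\lambda=\varphi\tau\qquad\text{with}\qquad
\sum_{\gamma\in G_\alpha(\Q)/\Gamma}\varphi(\gamma^{-1}y)\le1
\]
almost everywhere. We choose $\varphi\ge0$ strictly invariant under
$\Gamma U^\alpha(\Ad)$ and set
\[
\Phi_y(g)\coloneqq\varphi(g^{-1}y)^{1/2},\qquad g\in G_\alpha(\Ad)/\Gamma.
\]
The quotient $G_\alpha(\Ad)/G_\alpha(\Q)$ has finite volume. By Fubini's
theorem, $\Phi_y$ lies in
$\mathcal H\coloneqq L^2(G_\alpha(\Ad)/\Gamma)$ for $\tau$-almost all $y$,
and it is nonzero on a set of positive measure. Moreover,
\begin{equation}
\label{eq:equ}
\Phi_{guy}=g\Phi_y\qquad\text{for }g\in G_\alpha(\Ad),\ u\in U^\alpha(\Ad).
\end{equation}

As $\Gamma$ is amenable, $\mathcal H$ is weakly contained in the regular
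representation. It is thus tempered for each $G_\alpha(\Q_v)$. By
\cite{CHH}, its matrix coefficients on $G_\alpha(\Q_v)$ vanish at infinity,
and those of $G_\alpha(\Z_p)$-fixed vectors $\Phi$ are bounded by the
Harish-Chandra function. In particular,
\begin{equation}
\label{eq:tem}
|\langle g\Phi,\Phi\rangle|\le\frac3p\|\Phi\|^2
\qquad\text{for }g\in G_\alpha(\Q_p)\setminus G_\alpha(\Z_p).
\end{equation}

Suppose that $\alpha$ is of type $P$ or $U$, or that $m_\alpha$ vanishes
identically on some $V_{w_v}$. Then, at some place $v$, the matrix
$M_\alpha(y_v)$ is fixed by a unipotent one-parameter subgroup of
$G_\alpha(\Q_v)$. By Lemma~\ref{le:fib} and \eqref{eq:equ}, so is $\Phi_y$
for almost all $y$. Hence $\Phi_y=0$ almost everywhere, a contradiction.

In the remaining case, $\alpha$ is of type $T$, the matrices $M_\alpha(y_p)$
are invertible almost everywhere, and
$\sum_p\tau_{p,w}(F_{p,\alpha})=\infty$. For large $p$, choose
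$s_p\in\iota((\Z_p^*)^r)$ which fixes $z^\alpha$ and multiplies $c$ and $d$
by $x$ and $x^{-1}$, where $x^2\not\equiv1\bmod p$. It fixes $h_\alpha$, so
$\alpha(s_p)=1$, and
\[
M_\alpha(s_py_p)=M_\alpha(y_p)\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix}
=gM_\alpha(y_p)
\]
for a unique $g\in G_\alpha(\Q_p)$. Thus $s_p$ preserves $\tau$ and
$F_{p,\alpha}$, and Lemma~\ref{le:fib} gives $\Phi_{s_py}=g\Phi_y$. If
$y_p\in F_{p,\alpha}$, the two eigenlines of $g$ agree modulo $p$ while its
eigenvalues do not. In that case $g\notin G_\alpha(\Z_p)$.

Since $\mathcal H$ is separable, there is a vector $\Phi\ne0$, fixed by
$G_\alpha(\Z_p)$ for almost all $p$, such that
\[
\mathcal E\coloneqq\{y:\|\Phi_y-\Phi\|<\|\Phi\|/4\}
\]
has positive measure. Choose a set
$\mathcal C=\mathcal C_0\times\prod_{p>p_0}V(\Z_p)$ of finite measure with
$\tau(\mathcal E\cap\mathcal C)>\tau(\mathcal C)/2$. We may take $p_0$ as
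large as we like. By the Borel--Cantelli lemma, for almost all
$y\in\mathcal C$ there is a least prime $p>p_0$ with $y_p\in F_{p,\alpha}$.
This divides $\mathcal C$ into sets $\mathcal C_p$, and $\mathcal C_p$ is
$s_p$-invariant.

The set $\mathcal E$ fills more than half of some $\mathcal C_p$. Hence $y$
and $s_py$ both lie in $\mathcal E\cap\mathcal C_p$ for a set of $y$ of
positive measure. The corresponding elements
$g\notin G_\alpha(\Z_p)$ satisfy $\|g\Phi-\Phi\|<\|\Phi\|/2$, which
contradicts \eqref{eq:tem}.
\end{proof}

By Lemma~\ref{le:th1}, we can write
$G=G_1\times\prod_{\alpha\in\Theta_1}G_\alpha$.

\begin{cor}
\label{co:hul}
Let $E$ be a finite-dimensional $G$-module, and let $\zeta$ be a
$G(\Q)$-equivariant Borel map from $\Ym$ to the set of $\Q$-subspaces of $E$.
Then $\zeta(y)$ is $G_1$-stable for $\mu$-almost all $y$.
\end{cor}

\begin{proof}
We restrict to the set where $\zeta$ has a given dimension. Taking an
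exterior power, we may assume that its values are lines. Let $E'$ be a simple
summand of $E$ on which $G_1$ acts nontrivially. It suffices to show that the
projection of $\zeta(y)$ to $E'$ vanishes almost everywhere.

For some $\alpha\notin\Theta_1$, the space of coinvariants $E'_{U^\alpha}$ is
a simple $G_\alpha$-module of dimension at least two. By
Proposition~\ref{pr:hul}, the points $y\in\Ym^\alpha$ for which $\zeta(y)$
has nonzero image in $E'_{U^\alpha}$ form a null set. As $G(\Q)$ is Zariski
dense, every $y$ with nonzero projection to $E'$ has a $G(\Q)$-translate in
this set.
\end{proof}

\begin{cor}
\label{co:bou}
We have $\mu=\mu^\circ$, and hence $\Av_U\mu=\tau$.
\end{cor}

\begin{proof}
Let $E\subseteq\Rm$ be the simple $G$-module generated by $z_D$, and let
$\zeta(y)$ be the $\Q$-subspace of its elements which vanish at $y_\infty$.
It is a proper subspace because $y_\infty\in V$. We have to show that it is
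zero almost everywhere.

If $D$ lies in no $\Dm(\alpha)$ with $\alpha\in\Theta_1$, then $E$ is a
simple $G_1$-module, and Corollary~\ref{co:hul} applies. Otherwise $\alpha$
is unique, and $E=E_1\otimes\Q^2$ with an absolutely simple $G_1$-module
$E_1$. If $\zeta(y)$ is nonzero and $G_1$-stable, then for every
$\gamma\in G(\Q)$ the space $\zeta(\gamma y)$ contains a nonzero rational
combination of $a_D$ and $z_D$. We can choose $\gamma$ with
$\gamma y\in\Ym^\circ$. By Lemma~\ref{le:con}, such $y$ form a null set.
\end{proof}

\section{Proof of the Main Theorem}
\label{pro}

We keep the notation of Section~\ref{lim}. First, we find unipotent elements
in the stabilizers $G_y$.

\begin{lemma}
\label{le:uni}
There are a prime $p$, a separated set $\Theta\supseteq\Theta_1$, and a
decomposition $G=G_2\times\prod_{\alpha\in\Theta}G_\alpha$ with the following
property. For every $y\in V_{w_p}(\Q_p)$ and every simple factor $G'$ of
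$G_2$, the group $G_y(\Q_p)$ contains a unipotent element with nontrivial
component in $G'$.
\end{lemma}

\begin{proof}
For each $I$ choose a rational point $y_I\in V_I$ on the section of
Lemma~\ref{le:str}. Choose a number field $F$ such that, for all $I$ and all
simple factors $G'$ of $G$, the group $G_{y_I}(F)$ contains a unipotent
element with nontrivial component in $G'$ whenever $G_{y_I}(\overline\Q)$
does. Let $p$ be a large prime which splits completely in $F$, and fix $I$
with $V_{w_p}\subseteq V_I$. By Lemma~\ref{le:th1}, no $m_\alpha$ with
$\alpha\in\Theta_1$ vanishes identically on $V_I$.

Let $G'$ be a simple factor of $G$. Translating by $G(\Q_p)$, we may assume
that $y$ lies on the section. Suppose that $G'$ has a simple root $\alpha$
which is of type $P$ or $U$, or is of type $T$ with $m_\alpha=0$ on $V_I$.
Then a unipotent element $1\ne g\in G_\alpha(\Q_p)$ fixes $M_\alpha(y)$. By
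Lemma~\ref{le:fib}, some element of $gU^\alpha(\Q_p)$ fixes $y$, and it has
the required property.

Now suppose that all simple roots $\alpha$ of $G'$ are of type $T$ with
$m_\alpha\ne0$ on $V_I$. Write $y=sy_I$ with
$s\in\widetilde T(\overline\Q_p)$. Evaluating $h_\alpha$ shows that
$\alpha(s)\in\Q_p^*$ for these roots, so $s$ induces an automorphism of $G'$
over $\Q_p$. It maps the projection of $G_{y_I}$ to that of $G_y$. Unipotent
$\Q_p$-points of the projection lift to unipotent $\Q_p$-points of $G_y$, by
the Jordan decomposition in the Lie algebra. We are therefore done unless all
unipotent elements of $G_{y_I}(\overline\Q)$ have trivial component in $G'$.

In this exceptional case, the projection of $\widetilde G_{y_I}$ to $G'$ is a
spherical subgroup whose identity component is a torus. Counting dimensions,
we see that $G'=G_\alpha\cong\SL_2$ and that the projection lies in the
normalizer $N$ of a maximal torus. Over $\overline\Q$ we obtain an
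equivariant morphism $V_I\to\SL_2/N$. Hence $V_I$ carries a nonzero regular
$S$-invariant $B$-eigenfunction of weight $2\alpha$. This means that
$h_\alpha^2$ is regular on $V_I$.

Let $\Theta$ consist of $\Theta_1$ and the exceptional roots. Suppose that an
exceptional root $\alpha$ shares a color with another root
$\beta\in\Theta$. By Lemma~\ref{le:ort}, we have $n_{D,\alpha}=-1$ for some
$D\in\Dm(\beta)$. As $M_\beta(y_I)$ is invertible, $G_\beta y_I$ contains a
point where $z_D$ vanishes and no other $z_{D'}$ does. The function
$h_\alpha^2$ is not regular there, a contradiction. So $\Theta$ is separated.
\end{proof}

We use the measure classification of Ratner \cite{Ra} and Margulis--Tomanov
\cite{MT} in the following form.

\begin{theorem}[{cf.~\cite[Theorem~2]{To}}]
\label{th:rat}
Let $\Gamma\subseteq G(\Q)$ be a $\{\infty,p\}$-arithmetic subgroup, and let
$\Lambda\subseteq G(\Q_p)$ be generated by unipotent one-parameter subgroups.
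Let $\lambda$ be an ergodic $\Lambda$-invariant probability measure on
$G(\R\times\Q_p)/\Gamma$. Then there are a $\Q$-subgroup $L\subseteq G$, a
subgroup $L'$ of finite index in $L(\R\times\Q_p)$, and
$g\in G(\R\times\Q_p)$ such that $\Lambda\subseteq gL'g^{-1}$ and $\lambda$
is a $gL'g^{-1}$-invariant measure on $gL'\Gamma/\Gamma$.
\end{theorem}

\begin{prop}
\label{pr:inv}
The measure $\mu$ is $G_2(\Ad)$-invariant.
\end{prop}

\begin{proof}
Let $\Lambda_y$ be the group generated by the unipotent elements of
$G_{y_p}(\Q_p)$, and let $L(y)$ be the smallest $\Q$-subgroup of $G$ whose
$\Q_p$-points contain $\Lambda_y$. The map $y\mapsto\Lie L(y)$ is
$G(\Q)$-equivariant. It is Borel, since there are countably many
$\Q$-subgroups and containment in each is a semialgebraic condition on $y_p$.
By Corollary~\ref{co:hul}, $\Lie L(y)$ is $G_2$-stable almost everywhere. By
Lemma~\ref{le:uni}, it projects nontrivially to each simple factor of
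$\Lie G_2$. Therefore
\begin{equation}
\label{eq:big}
G_2\subseteq L(y)\qquad\text{for $\mu$-almost all }y.
\end{equation}

Let $X\coloneqq G(\Ad)/G(\Q)$, and consider the measure
\[
\mathfrak m\coloneqq\int_X\delta_{gG(\Q)}\otimes g_*\mu\,dg
\]
on $X\times\Ym$. It is invariant under the diagonal action of $G(\Ad)$.
Let $0\le f\in C_c(\Ym)$. By Corollary~\ref{co:bou}, we have
$\int_{[U]}(gu)_*\mu(f)\,du=\tau(f)$ for every $g$. Integrating in Iwasawa
coordinates over a Siegel set which covers $X$, we obtain
$\int_Xg_*\mu(f)\,dg\ll\tau(f)$. The image of $\mathfrak m$ on $\Ym$ is
therefore a Radon measure.

We disintegrate $\mathfrak m$ over this image into probability measures
$\mathfrak m_y$ on $X$. The map $y\mapsto\mathfrak m_y$ can be chosen
strictly equivariant on an invariant conull set
(cf.~\cite[Appendix~B]{Zi}). Then $\mathfrak m_y$ is $\Lambda_y$-invariant.
By \eqref{eq:big}, for almost all $y$ we have $G_2\subseteq L(g^{-1}y)$ for
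$\mathfrak m_y$-almost all $gG(\Q)$. We fix such a point $y$.

Let $K$ be a compact open subgroup of the group of adelic points of $G$ away
from $\infty$ and $p$. By strong approximation,
$K\backslash X=G(\R\times\Q_p)/\Gamma$ with $\Gamma=G(\Q)\cap K$. We apply
Theorem~\ref{th:rat} to the $\Lambda_y$-ergodic components of the image of
$\mathfrak m_y$. For every $g'\in gL'$ we have
$g'^{-1}\Lambda_yg'\subseteq L'$, that is, $L(g'^{-1}y)\subseteq L$. Hence
$G_2\subseteq L$ for almost all components. The normal subgroup $G_2(\R)$ has
no proper subgroup of finite index, so it preserves these components.

As $K$ is arbitrary, $\mathfrak m_y$ is $G_2(\R)$-invariant. Thus
$\mathfrak m$ is invariant under $G_2(\R)$ acting on $X$ alone. In other
words, the continuous functions $g\mapsto g_*\mu(f)$ are left
$G_2(\R)$-invariant. It follows that $\mu$ is invariant under
$G_2(\R)G_2(\Q)$, which is dense in $G_2(\Ad)$.
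\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $f$ be factorizable. By Proposition~\ref{pr:inv}, the continuous function
$u\mapsto u_*\mu(f)$ on $[U]$ factors through $(\Ad/\Q)^\Theta$. We have
$\mu=\mu^\circ$, and every subset of $\Theta$ is separated. By
Proposition~\ref{pr:ave}, the constant Fourier coefficient of this function
is $\tau(f)$ and all the others vanish. Hence $\mu=\tau$.

We have shown that every sequence $(t_\nu,w_\nu)$ with $w_\nu/t_\nu$ bounded
has a subsequence along which $\mu_\nu(f)-\tau_\nu(f)\to0$ for all
$f\in C_c(\Ym)$. For given $f$, both terms vanish when $w_\nu/t_\nu$ lies
outside a bounded set. This is the asserted uniform estimate.
\end{proof}

\section{Applications and examples}
\label{exa}

We again write $w$ for an element of $(\Z\setminus0)^n$, and $t$ is always
admissible.

\begin{cor}
Let $\Omega=\prod_p\Omega_p$ be a compact open set of finite adelic points of
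$V$, let $O\subseteq V(\R)$ be open, and let $\mathcal K\subseteq\pi(O)$ be
compact. Assume that $H(t)$ is large enough in terms of these data. If
$w/t\in\mathcal K$ and every $\Omega_p$ meets $V_w$, then $V_w$ has a
rational point in $tO\times\Omega$.
\end{cor}

\begin{proof}
Choose $f_\infty\ge0$ supported in $O$ whose fibre integrals are positive on
$\mathcal K$, and let $f\coloneqq f_\infty\mathbf1_\Omega$. Each function
$w\mapsto\tau_{p,w}(\Omega_p)$ is locally constant with compact support, so
its nonzero values are bounded below. Hence the main term is
$\gg\Sf(w)J(t)$.
\end{proof}

The second application is a formula of Bateman--Horn type. We set
$\vartheta(x)\coloneqq\log x$ if $x$ is a prime and $\vartheta(x)\coloneqq0$
otherwise. Let $\omega'\coloneqq\omega\wedge dW_1\wedge\dots\wedge dW_n$. Let
$\tau^*$ be the product of $|\omega'|_\infty$, restricted to
$\pi^{-1}(\R_{>0}^n)$, and the measures $(1-1/p)^{-n}|\omega'|_p$, restricted
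to $\pi^{-1}((\Z_p^*)^n)$.

\begin{cor}
Let $f\in C_c(V(\Ad))$. If $H(t)$ and all $t_i$ tend to infinity, then
\[
\frac1{J(t)\,t_1\cdots t_n}\sum_{y\in V(\Q)}f(t^{-1}y)
\prod_{i=1}^n\vartheta(W_i(y))\longrightarrow\int f\,d\tau^*.
\]
\end{cor}

\begin{proof}
We may assume that $f$ is factorizable. We sum the Main Theorem over tuples
of primes $w_i\ll t_i$. For these $\Sf(w)\ll1$, so the error terms are
negligible. The main term for $w$ is
\[
J(t)\int f_\infty\,d\tau_{\infty,w/t}\,\prod_p\int f_p\,d\tau_{p,w}.
\]
At most $n$ primes divide $\bar w$. By Lemmas~\ref{le:int} and~\ref{le:den},
the product of the factors with $p>p_0$ is therefore $1+O(1/p_0)$. The other
factors are continuous functions of $w/t\in\R^n$ and of $w\in\Z_p^n$. We
apply the prime number theorem in arithmetic progressions to them and let
$p_0\to\infty$.
\end{proof}

\begin{example}
Let $Y$ be the wonderful compactification of a split adjoint group. All
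simple roots are of type $U$, and $Z$ is the Vinberg monoid
(cf.~\cite{Br}). For $w=(1,\ldots,1)$ one counts integral points of the
simply connected group, as in \cite{DRS} and \cite{EM}. For $w_i\asymp t_i$
one obtains equidistribution of Hecke points, as in \cite{COU}.
\end{example}

\begin{example}
Let $G\coloneqq\SL_2\times\SL_2$, and let $Y$ be the blow-up of
$\Pb(\operatorname{Mat}_2)\times\Pb^1$ along $\{(g,x):gx=0\}$. Then $Z$ is
the cone over the Grassmannian of planes in $\Q^5$, with equations
\[
gx=W_2x',\qquad\operatorname{adj}(g)\,x'=W_1x,\qquad\det g=W_1W_2,
\]
and $V$ is the set where $g$, $x$, and $x'$ are nonzero. Both simple roots
are of type $T$. The stabilizer of a general point is a one-dimensional
unipotent group, which lies in a continuous family of diagonal subgroups
$\SL_2$. The Main Theorem counts the integral solutions with prescribed
$W_1$ and $W_2$ for which $g$, $x$, and $x'$ are primitive and have three
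independent sizes. The character $J$ is the product of these sizes.
\end{example}

\begin{example}
Let $G$ be arbitrary, and let $Y$ be a smooth complete embedding of
$G/T[U,U]$. All simple roots are of type $T$, and the general fibre is
$G/[U,U]$. The stabilizers are thus unipotent, in arbitrary rank.
\end{example}

\section{Comparison with earlier approaches}
\label{com}

For a single homogeneous space, asymptotic formulas for integral points go
back to Duke, Rudnick, and Sarnak \cite{DRS} and to Eskin and McMullen
\cite{EM}. Borovoi and Rudnick \cite{BR} related them to the
Hardy--Littlewood density. A recent treatment is \cite{Zh}. These results do
not address a varying level.

For varying level, Hecke operators were used by Sarnak \cite{Sa}, by Clozel,
Oh, and Ullmo \cite{COU}, and by Gan and Oh \cite{GaO}. For general
stabilizers, the last work requires levels of a special shape. Eskin and Oh
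\cite{EO} treat semisimple stabilizers by unipotent flows under a
non-focusing assumption. Einsiedler, Margulis, and Venkatesh
\cite[Section~17]{EMV} obtain a rate for certain prehomogeneous
hypersurfaces. The equidistribution theorems for adelic periods in
\cite{GoO} and \cite{ELMW} also concern semisimple groups, and their
application requires control of the intermediate subgroups. Several of these
works give error terms or allow nonsplit groups, which we do not. The Main
Theorem, on the other hand, allows any number of invariants, non-reductive
stabilizers, and all nonzero levels. Non-focusing is a conclusion here
(Corollary~\ref{co:hul}), and no classification of spherical subgroups or of
their overgroups is used.

Takloo-Bighash, Tanimoto, and Tschinkel \cite{TTT} have recently proved
Manin's conjecture, with equidistribution for all heights, for a class of
spherical homogeneous spaces with reductive stabilizer. In Cox coordinates,
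such counts are sums over the values of the $W_i$, and their argument uses
the primes at which a point meets the boundary. Once $w$ is prescribed, these
primes are no longer free. We use the prime factors of the $z_D$ instead.
The passage from Linnik equidistribution to prime values is due to
Kotsovolis and Woo \cite{KW}, who treat determinants and Pfaffians.

Some ideas in the proof have other precedents. The reduction to the groups
$G_\alpha$ and the division into types follow Knop \cite{Kn} and Luna
\cite{Lu}. Computing $\Av_U\mu$ amounts to testing against Eisenstein series,
and the combination of such information with measure rigidity occurs in
\cite{ELMV}. Corollary~\ref{co:hul} is a statement about algebraic hulls in
the spirit of \cite{Zi}.

\end{document}
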